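# Finite-dimensional modules and supports for rational Cherednik algebras of all complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be any complex reflection group and $c$ any parameter. We prove that the classes of the finite-dimensional modules of the rational Cherednik algebra $H_c(W)$ span exactly the kernel of an explicit symmetric integer matrix $\Gamma$, built from the character table and power maps of $W$. This gives the number of finite-dimensional simple modules and their lowest weights. More generally, we determine the support and the Harish-Chandra series of every simple module in category $\mathcal O$ by linear conditions on characters of $W$. We deduce the number of simple modules of the Hecke algebra of $W$ at any parameter. The matrix $\Gamma$ also determines the blocks. The proofs do not use the classification of reflection groups.

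## 1. Introduction

### 1.1. The problem

Let $W\subset GL(\mathfrak h)$ be a finite complex reflection group, $S$ its set of reflections, and $c:S\to\mathbb C$ a conjugation-invariant function. For $s\in S$, choose eigenvectors $\alpha_s\in\mathfrak h^*$ and $\alpha_s^\vee\in\mathfrak h$ with eigenvalues $\lambda_s\ne1$ and $\lambda_s^{-1}$, normalised by $\alpha_s(\alpha_s^\vee)=2$. The rational Cherednik algebra $H_c(W)$ [EG] is the quotient of $T(\mathfrak h\oplus\mathfrak h^*)\rtimes W$ by the relations

$$[x,x']=[y,y']=0,\qquad [y,x]=x(y)-\sum_{s\in S}c(s)\,\alpha_s(y)\,x(\alpha_s^\vee)\,s, \tag{1}$$

for $x,x'\in\mathfrak h^*$ and $y,y'\in\mathfrak h$.

A *parabolic subgroup* is the stabiliser $Q=W_b$ of a point $b\in\mathfrak h$. Put

$$\Omega_Q=\sum_{s\in S\cap Q}\frac{2c(s)}{\lambda_s-1}\,s\in Z(\mathbb CQ),\qquad \Omega=\Omega_W .$$

Let $h_\tau$ be the scalar by which $\Omega$ acts on $\tau\in\operatorname{Irr}W$. Write $\sigma\succ\tau$ if $h_\sigma-h_\tau\in\mathbb Z_{>0}$.

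Category $\mathcal O$ [GGOR] has standard modules $\Delta(\tau)=\mathbb C[\mathfrak h]\otimes\tau$, with simple quotients $L(\tau)$. It contains all finite-dimensional modules. We use the same letter for a representation and its character. We identify $\mathbb C\otimes K_0(\mathcal O)$ with the space of class functions on $W$ by $[\Delta(\tau)]=\tau$, and we extend class functions linearly to $\mathbb CW$.

The support of $L(\tau)$ as a $\mathbb C[\mathfrak h]$-module is $W\mathfrak h^Q$ for some parabolic subgroup $Q$ [BE]. The basic problem is to find this support, and in particular to decide when $L(\tau)$ is finite-dimensional.

### 1.2. Previous results

* **Symmetric groups.** Berest, Etingof and Ginzburg [BEG] classified the finite-dimensional modules. Wilcox [W] determined all supports.
* **The groups $G(\ell,1,n)$.** Shan and Vasserot [SV] counted the simple modules with given support, and Losev [L] computed the supports. These works use categorical actions special to this series.
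* **Other Coxeter groups.** After work on individual cases [C, BPu, N1], Losev and Shelley-Abrahamson [LS] counted the simple modules of each support in the exceptional types. The classification of finite-dimensional modules at equal parameters was completed in [LS, N2].
* **Non-real exceptional groups.** Individual cases have been treated, such as $G_{12}$ [BPo].
* **Arbitrary $W$.** The support of $L(\mathrm{triv})$ was found by Griffeth and Juteau [GJ], extending [VV, E1]. For general $\tau$, Griffeth, Gusenbauer, Juteau and Lanini [GGJL] gave a necessary condition for finite-dimensionality.

To my knowledge, no necessary and sufficient condition in terms of the group $W$, and no formula for the number of finite-dimensional simple modules, was known in general.

### 1.3. Results

Define a matrix indexed by $\operatorname{Irr}W$ by

$$\Gamma_{\sigma\tau}=\frac1{|W|}\sum_{w\in W}\overline{\sigma(w)}\,\tau(w)\,\operatorname{tr}_{\mathfrak h}\!\big(w^{\,h_\tau-h_\sigma}\big)\quad\text{if }h_\tau-h_\sigma\in\mathbb Z,$$

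and $\Gamma_{\sigma\tau}=0$ otherwise. Since $w\mapsto\operatorname{tr}_{\mathfrak h}(w^m)$ is a virtual character, $\Gamma$ is a symmetric integer matrix.

**Theorem A.** *For a class function $\chi=\sum_\tau n_\tau\tau$, the following are equivalent.*

*(a) $\chi$ is a linear combination of classes of finite-dimensional modules.*

*(b) For each $w$, the graded character $\sum_\tau n_\tau\tau(w)t^{h_\tau}/\det_{\mathfrak h^*}(1-tw)$ is a finite linear combination of powers of $t$.*

*(c) $\chi(we^{u\Omega})=0$ whenever $w\in W$, $u\in\mathbb C$, and $e^u$ is an eigenvalue of $w$ on $\mathfrak h$.*

*(d) The vector $(n_\tau)$ lies in $\ker\Gamma$.*

*Consequently, the number of finite-dimensional simple $H_c(W)$-modules is $\dim\ker\Gamma$. The module $L(\tau)$ is finite-dimensional if and only if column $\tau$ of $\Gamma$ is a linear combination of the columns $\sigma\succ\tau$.*

The matrix $\Gamma$ depends only on which differences $h_\tau-h_\sigma$ are integers, and on their residues modulo $|W|$. So for each $W$, finitely many matrices cover all parameters.

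To describe all supports we iterate condition (c). An *eigenflag* $F=(w;v_1,\dots,v_k;u_1,\dots,u_k)$, with $k\ge0$, consists of $w\in W$, linearly independent vectors $v_j\in\mathfrak h$, and numbers $u_j\in\mathbb C$ such that $wv_j=e^{u_j}v_j$. Let $W_j$ be the subgroup of $W$ fixing $v_1,\dots,v_j$. Put $W_0=W$, $u_0=0$, $W_F=W_k$, and

$$\Phi_F=w\,\exp\Big(\sum_{j=1}^k(u_j-u_{j-1})\,\Omega_{W_{j-1}}\Big)\in\mathbb CW .$$

The elements $\Omega_{W_j}$ commute with each other and with $w$.

**Theorem B.** *Let $Z\subset\mathfrak h$ be a $W$-stable union of subspaces $\mathfrak h^Q$. Let $\mathcal F_Z$ be the set of eigenflags with $\mathfrak h^{W_F}\not\subset Z$. The classes of the modules in $\mathcal O$ supported in $Z$ span exactly*

$$\{\chi:\ \chi(\Phi_F)=0\text{ for all }F\in\mathcal F_Z\}.$$

*The support of $L(\tau)$ lies in $Z$ if and only if column $\tau$ of the matrix $(\sigma(\Phi_F))_{F\in\mathcal F_Z,\ \sigma\in\operatorname{Irr}W}$ is a linear combination of the columns $\sigma\succ\tau$.*

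Finitely many rows suffice. Indeed, adding $2\pi i$ to each of $u_j,\dots,u_k$ multiplies $\Phi_F$ by $\exp(2\pi i\Omega_{W_{j-1}})$. Any $|W|$ consecutive powers of this invertible element span the same space as all its integer powers. So each difference $u_j-u_{j-1}$ can be restricted to finitely many values.

Theorem 5.2 below is a refinement that also determines the Harish-Chandra series of each $L(\tau)$.

Let $\mathcal H$ be the Hecke algebra of $W$ whose parameter corresponds to $c$ under the KZ functor. Up to rescaling the generators, every Hecke parameter with nonzero eigenvalues arises in this way.

**Corollary C.** *The number of simple $\mathcal H$-modules is the rank of the matrix $(\sigma(\Phi_F))$, where $F$ runs over the eigenflags with $W_F=1$. Two finite-dimensional $\mathcal H$-modules have the same composition factors if and only if they have the same traces on the algebraic braids $\beta_F$ defined in Section 6.*

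For Coxeter groups, characters of $\mathcal H$ are determined by their values on minimal length class representatives [GP]. Corollary C provides a substitute for all complex reflection groups.

**Theorem D.** *Let $\Delta(\tau)^i$ be the Jantzen filtration for the deformation $(1+\eta)c$. Then*

$$\sum_{i\ge1}[\Delta(\tau)^i]=\sum_{\sigma\succ\tau}\Gamma_{\sigma\tau}[\Delta(\sigma)].$$

*The blocks of $\mathcal O$, and hence those of $\mathcal H$, correspond to the connected components of the graph on $\operatorname{Irr}W$ that joins $\sigma$ and $\tau$ when $\Gamma_{\sigma\tau}\ne0$.*

These theorems do not give the characters of all the $L(\tau)$. They determine the supports without knowing those characters.

### 1.4. Method

The main point is the implication (c)$\Rightarrow$(a): the infinite tails of the characters of distinct simple modules cannot cancel. We show that if the graded traces of group elements have no poles, then neither does the graded trace of any element of degree zero.

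The induction we use adapts the treatment of ordinary traces by Konstein and Tyutin [KT]. Graded and twisted traces are studied in [ES, KMP]. The additional step here is a comparison of double poles in the Euler equation.

Theorem B follows by restricting to stabilisers of lines, with a twist that appears in [GGJL], and using projective modules. Theorem D is independent of this argument. It uses the homotopy formula of Dunkl and Opdam [DO], and passes from a sum formula to blocks as in [LM].

## 2. Preliminaries

### 2.1. A more general setting

For the induction we need *data* $(G,W,\mathfrak h,c)$. Here $G$ is a finite group acting linearly on $\mathfrak h$, and $W$ is a normal subgroup that acts faithfully as a reflection group. The function $c$ is defined on the reflections of $W$ and is $G$-invariant.

Let $H(G)$ be the quotient of $T(\mathfrak h\oplus\mathfrak h^*)\rtimes G$ by (1). Then

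$$H(G)=H_c(W)\otimes_{\mathbb CW}\mathbb CG\cong S\mathfrak h^*\otimes\mathbb CG\otimes S\mathfrak h .$$

This algebra is graded by $\deg\mathfrak h^*=1$, $\deg\mathfrak h=-1$ and $\deg G=0$. The grading is induced by the Euler element $\mathrm{eu}=\sum_i x_iy_i+\Omega$, where $(x_i)$ and $(y_i)$ are dual bases.

The element $\Omega$ is central in $\mathbb CG$, so $h_\tau$ and $\succ$ make sense on $\operatorname{Irr}G$. Eigenflags are defined as before, with $w$ replaced by any $g\in G$. The groups $W_j$ remain subgroups of $W$.

Let $\mathcal O(G)$ consist of the $H(G)$-modules that lie in category $\mathcal O$ of $H_c(W)$. By the general theory in [GGOR, §2], it is a highest weight category. We denote its standard, costandard, simple and indecomposable projective objects by $\Delta(\tau),\nabla(\tau),L(\tau),P(\tau)$, for $\tau\in\operatorname{Irr}G$. Each object $M$ is the direct sum of finite-dimensional generalised eigenspaces $M_\lambda$ of $\mathrm{eu}$. On $S^m\mathfrak h^*\otimes\tau\subset\Delta(\tau)$, the element $\mathrm{eu}$ acts by $h_\tau+m$.

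We again identify $[\Delta(\tau)]$ with $\tau$, and write $\langle\ ,\ \rangle$ for the usual Hermitian product of class functions. We use three standard facts:

$$[L(\tau)]\in\tau+\sum_{\sigma\succ\tau}\mathbb Z\sigma, \tag{2}$$

$$\langle[P],[M]\rangle=\dim\operatorname{Hom}(P,M)\quad\text{for $P$ projective}, \tag{3}$$

$$[M]=\sum_i(-1)^i\operatorname{Tor}_i^{\mathbb C[\mathfrak h]}(\mathbb C,M). \tag{4}$$

For (3), note that $\Delta(\tau)$ and $\nabla(\tau)$ have the same graded character, hence the same class. Moreover $\dim\operatorname{Hom}(P,\nabla(\tau))$ is the multiplicity of $\Delta(\tau)$ in a standard filtration of $P$. In (4), both sides are additive and they agree on standard modules.

An object of $\mathcal O(G)$ is projective if and only if its restriction to $\mathcal O(W)$ is projective. Indeed, restriction has the exact right adjoint $\mathbb CG\otimes_{\mathbb CW}-$, and $\operatorname{Hom}_{H(G)}=(\operatorname{Hom}_{H(W)})^{G/W}$.

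**Lemma 2.1.** *Let $J\subset\operatorname{Irr}G$. Then $\tau\in J$ if and only if the span of $\{[L(\sigma)]:\sigma\in J\}$ meets $\tau+\sum_{\sigma\succ\tau}\mathbb C\sigma$.*

*Proof.* By (2), this affine space contains $[L(\tau)]$, and each of its elements has coefficient $1$ on $[L(\tau)]$ in the basis of simple modules. ∎

Fix a set $\Psi\subset\mathbb C$ of representatives for the classes of the numbers $h_\tau$ modulo $\mathbb Z$. Then $\mathcal O(G)=\bigoplus_{\psi\in\Psi}\mathcal O_\psi$, where the eigenvalues of $\mathrm{eu}$ on $\mathcal O_\psi$ lie in $\psi+\mathbb Z$. For $\chi=\sum n_\tau\tau$, $a\in\mathbb CG$ and $\zeta=e^u$, we have

$$\chi(ae^{u\Omega})=\sum_{\psi\in\Psi}e^{u\psi}\sum_{\tau:\ h_\tau\in\psi+\mathbb Z}n_\tau\,\tau(a)\,\zeta^{h_\tau-\psi}. \tag{5}$$

The functions $u\mapsto e^{u\psi}$ are linearly independent on any coset of $2\pi i\mathbb Z$. Hence the left side of (5) vanishes for all logarithms $u$ of $\zeta$ if and only if every inner sum vanishes.

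### 2.2. Parabolic restriction

Adding a trivial summand to the reflection representation does not change category $\mathcal O$ or its labelling. We make this identification without further comment. We use the following results of Bezrukavnikov and Etingof.

**(BE1)** [BE, 3.9–3.11, 3.14, 3.21–3.23] Let $Q=W_b$. There is an exact functor $\operatorname{Res}_b:\mathcal O(W)\to\mathcal O(Q)$ with an exact right adjoint $\operatorname{Ind}_b$. In particular, $\operatorname{Res}_b$ preserves projectives. On Grothendieck groups, these functors are restriction and induction of class functions. We have $\operatorname{Res}_bM\ne0$ if and only if $b\in\operatorname{Supp}M$. If $L$ is simple with support $W\mathfrak h^Q$, then $\operatorname{Res}_bL$ is finite-dimensional, as a module for the Cherednik algebra of $Q$ acting on $\mathfrak h/\mathfrak h^Q$.

We also write $\operatorname{Res}_Q$ and $\operatorname{Ind}_Q$ for these functors.

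**(BE2)** [BE, Theorems 2.3 and 3.2] The completion $\widehat M$ of $M$ at $b$ is a module for the Cherednik algebra of $Q$ acting on $\mathfrak h$. An element $x\in\mathfrak h^*$ acts by $x-x(b)$, and $y\in\mathfrak h$ acts by

$$y^{(b)}=\mathrm{pr}_b\circ y+\sum_{s\in S\setminus Q}\frac{2c(s)}{1-\lambda_s}\frac{\alpha_s(y)}{\alpha_s}. \tag{6}$$

Here $y$ acts on the completion of $M$ along the orbit $Wb$, and $\mathrm{pr}_b$ is the projection to the summand at $b$. The module $\widehat M$ is the completion at $0$ of $\mathbb C[\mathfrak h^Q]\otimes\operatorname{Res}_bM$. Any object of category $\mathcal O$ is recovered from its completion at $0$ as the space of vectors on which $\mathfrak h$ acts locally nilpotently.

## 3. Proof of Theorem A

We first prove (c)$\Leftrightarrow$(d). Expanding the definition of $\Gamma$ gives

$$\sum_{\sigma,\tau}\overline{n_\sigma}\,\Gamma_{\sigma\tau}\,n_\tau=\frac1{|W|}\sum_{\psi\in\Psi}\sum_{w\in W}\sum_{\zeta}\Big|\sum_{\tau:\ h_\tau\in\psi+\mathbb Z}n_\tau\,\tau(w)\,\zeta^{h_\tau-\psi}\Big|^2,$$

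where $\zeta$ runs over the eigenvalues of $w$ on $\mathfrak h$, with multiplicity. Thus $\Gamma$ is positive semidefinite. By (5), its kernel is given by condition (c).

The implication (a)$\Rightarrow$(b) is clear. For (b)$\Rightarrow$(c), put $t=e^u$. The numerator in (b) is then $\chi(we^{u\Omega})$, and the denominator vanishes when $t$ is an eigenvalue of $w$ on $\mathfrak h$.

The last two assertions of the theorem follow from (a)$\Leftrightarrow$(d) and Lemma 2.1. It remains to prove (c)$\Rightarrow$(a), which we do for any datum.

**Theorem 3.1.** *Let $\chi$ be a class function on $G$. Suppose that $\chi(ge^{u\Omega})=0$ whenever $e^u$ is an eigenvalue of $g\in G$ on $\mathfrak h$. Then $\chi$ is a linear combination of classes of finite-dimensional simple $H(G)$-modules.*

*Proof.* Write $\chi=\sum n_\tau\tau$ and $H=H(G)$. By (5), we may assume that all $\tau$ with $n_\tau\ne0$ have $h_\tau$ in a single class $\psi+\mathbb Z$. Let $N$ be the maximum of $h_\tau-\psi$ over all $\tau\in\operatorname{Irr}G$ in this class.

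Let $H^0$ be the degree zero part of $H$. For $a\in H^0$, put

$$T(a)=\sum_\tau n_\tau\sum_{j\in\mathbb Z}\operatorname{tr}\big(a\mid\Delta(\tau)_{\psi+j}\big)\,t^j\in\mathbb C((t)).$$

These series satisfy the Euler equation

$$T\big((\mathrm{eu}-\psi)a\big)=t\frac{d}{dt}T(a). \tag{7}$$

Filter $H^0$ by $A_k=\sum_{j\le k}S^j\mathfrak h^*\cdot S^j\mathfrak h\cdot\mathbb CG$. Then

$$A_k/A_{k-1}=\bigoplus_{g\in G}(S^k\mathfrak h^*\otimes S^k\mathfrak h)\,g. \tag{8}$$

By (1), the vector factors in a monomial of $A_k$ can be reordered freely modulo $A_{k-1}$.

**Step 1: a recursion.** Let $v$ be an element of $\mathfrak h^*$ or $\mathfrak h$ with $gvg^{-1}=\mu v$. Let $p\in H$ have degree $-\deg v$, and put $\kappa=\mu t^{\deg v}$. Cyclicity of the trace gives

$$T(vpg)=t^{\deg v}\,T(pgv)=\kappa\,T(pvg).$$

Therefore

$$T(vpg)=\frac{\kappa}{1-\kappa}\,T([p,v]g). \tag{9}$$

For $k\geq 1$, this expresses $T$ on $A_k$ in terms of $T$ on $A_{k-1}$. The initial values are

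$$T(g)=\frac{\sum_\tau n_\tau\,\tau(g)\,t^{h_\tau-\psi}}{\det_{\mathfrak h^*}(1-tg)}. \tag{10}$$

The function $\kappa/(1-\kappa)$ is bounded as $t\to\infty$. Its only pole is simple and lies at a root of unity. By induction, every $T(a)$ is a rational function whose poles in $\mathbb C^\times$ are roots of unity, and

$$T(a)=O(t^N)\quad\text{as }t\to\infty. \tag{11}$$

The exponent $N$ does not depend on $a$.

Fix a root of unity $\zeta=e^{u_0}$.

**Step 2: $T(g)$ is regular at $\zeta$ for all $g\in G$.** The denominator in (10) vanishes at $\zeta$ to order $r=\dim\ker_{\mathfrak h}(g-\zeta)$. With $t=e^u$, the numerator is $e^{-u\psi}\chi(ge^{u\Omega})$.

The $j$-th derivative of $\chi(ge^{u\Omega})$ at $u_0$ is $\chi(g\Omega^je^{u_0\Omega})$. This is a linear combination of the numbers $\chi(gs_1\cdots s_je^{u_0\Omega})$, with $s_1,\dots,s_j\in S$. If $j<r$, these $j$ reflections fix a common nonzero vector in $\ker(g-\zeta)$, so $gs_1\cdots s_j$ has eigenvalue $\zeta$. By hypothesis, all these numbers vanish. Hence the numerator vanishes to order at least $r$.

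**Step 3: $T(a)$ is regular at $\zeta$ for all $a\in H^0$.** Let $k\ge1$, and assume the claim for $A_{k-1}$. Use the local coordinate $z=\log(t/\zeta)$, so that $t\,d/dt=d/dz$.

By (9), $T(a)$ has at most a simple pole at $\zeta$ for $a\in A_k$. Let $\rho(a)$ be its coefficient of $z^{-1}$. This is a linear form on $A_k/A_{k-1}$. We show that $\rho$ vanishes on the summand of $g$ in (8), by induction on $r=\dim\ker_{\mathfrak h}(g-\zeta)$.

Choose a basis of $\mathfrak h$ with $gy_i=\zeta_iy_i$, and let $(x_i)$ be the dual basis. Put $I=\{i:\zeta_i=\zeta\}$, so that $|I|=r$. In (9) we have $\kappa=t/\zeta_i$ for $v=x_i$, and $\kappa=\zeta_i/t$ for $v=y_i$. Let $f$ be a monomial of degree $k$ in the $x_i$ and degree $k$ in the $y_i$.

Suppose first that $f$ contains $x_i$ or $y_i$ with $i\notin I$. Move that factor to the front and apply (9). The factor $\kappa/(1-\kappa)$ is regular at $\zeta$, so $\rho(fg)=0$. In particular, this settles the case $r=0$.

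Now suppose that all indices occurring in $f$ lie in $I$. Then $r\ge1$. By (7) and (9),

$$\frac d{dz}T(fg)=T\big((\Omega-\psi)fg\big)+\sum_i\frac{t}{\zeta_i-t}\,T\big([y_if,x_i]\,g\big).$$

Every argument of $T$ in this equation lies in $A_k$. The factor $t/(\zeta_i-t)$ is regular for $i\notin I$, and equals $-z^{-1}+O(1)$ for $i\in I$. Comparing coefficients of $z^{-2}$ gives

$$\rho(fg)=\sum_{i\in I}\rho\big([y_if,x_i]\,g\big). \tag{12}$$

Expand each commutator by the Leibniz rule. In each term, one factor $y_j$, necessarily with $j\in I$, is replaced by

$$[y_j,x_i]=\delta_{ij}-\sum_{s}c(s)\,\alpha_s(y_j)\,x_i(\alpha_s^\vee)\,s .$$

The terms $\delta_{ij}$ contribute

$$\sum_{i\in I}(1+\deg_{y_i}f)\,\rho(fg)=(r+k)\,\rho(fg).$$

A term containing $s$ lies in the summand of $sg$ in (8). It can be nonzero only if $\alpha_s(y_j)\ne0$ and $x_i(\alpha_s^\vee)\ne0$. Since $i\in I$, the second condition implies $\alpha_s^\vee\notin\operatorname{im}(g-\zeta)$. If $sgv=\zeta v$, then

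$$(g-\zeta)v=\zeta(s^{-1}-1)v\in\operatorname{im}(g-\zeta)\cap\mathbb C\alpha_s^\vee=0 .$$

Thus $\ker(sg-\zeta)\subset\ker(g-\zeta)\cap\ker\alpha_s$. The latter space has dimension $r-1$, since $\alpha_s(y_j)\ne0$. By induction on $r$, the form $\rho$ kills every term containing a reflection.

Equation (12) therefore reads $\rho(fg)=(r+k)\rho(fg)$. Since $r+k\ge2$, we get $\rho(fg)=0$. This completes both inductions.

**Step 4: conclusion.** By Step 3 and (11), every $T(a)$ is a Laurent polynomial of degree at most $N$. Put $\lambda=\psi+N+1$, and write $\chi=\sum m_\sigma[L(\sigma)]$, where $h_\sigma\in\psi+\mathbb Z$. Traces are additive on exact sequences, so

$$\sum_\sigma m_\sigma\operatorname{tr}\big(a\mid L(\sigma)_\lambda\big)=0\qquad\text{for all }a\in H^0 .$$

Let $L$ be simple with $L_\lambda\ne0$. Any nonzero vector of $L_\lambda$ generates $L$ over $H$, so it generates $L_\lambda$ over $H^0$. Thus $L_\lambda$ is a simple $H^0$-module. It determines $L$, because $L$ is the quotient of $H\otimes_{H^0}L_\lambda$ by the largest graded submodule that is zero in degree $\lambda$.

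Characters of pairwise non-isomorphic finite-dimensional simple modules are linearly independent. Hence $m_\sigma=0$ whenever $L(\sigma)_\lambda\ne0$.

Finally, suppose $L(\sigma)_\lambda=0$. We have $\lambda-h_\sigma\in\mathbb Z_{>0}$, and $L(\sigma)$ is generated over $S\mathfrak h^*$ by its lowest weight space. So all higher weight spaces vanish too, and $L(\sigma)$ is finite-dimensional. ∎

## 4. Restriction to a line

Let $(G,W,\mathfrak h,c)$ be a datum, and let $\ell=\mathbb Cb$ be a line in $\mathfrak h$. Let $G'\subset G$ be the stabiliser of $\ell$, and let $\varepsilon:G'\to\mathbb C^\times$ be its character on $\ell$. Put $W'=W_b$.

Choose a $G'$-stable complement $\mathfrak h'$ to $\ell$, and let $g\in G'$ act on it by the twisted operator $\varepsilon(g)^{-1}g$. By Steinberg's theorem, $W'$ is a reflection group. So $(G',W',\mathfrak h',c)$ is a datum of smaller dimension. Its parabolic subgroups are the parabolic subgroups of $W$ contained in $W'$.

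**Proposition 4.1.** *For each $\psi\in\Psi$ there is an exact functor $R=R_{\ell,\psi}:\mathcal O_\psi\to\mathcal O(G')$ such that*

*(i) the restriction of $RM$ to $\mathcal O(W')$ is $\operatorname{Res}_bM$;*

*(ii) $[R\Delta(\tau)]=\varepsilon^{\,h_\tau-\psi}\cdot\tau|_{G'}$.*

*Proof.* Let $M\in\mathcal O_\psi$. For $g\in G'$, let $\tilde g$ act on $M_{\psi+j}$ by $\varepsilon(g)^jg$. This defines an action of $G'$, and $\tilde g=g$ for $g\in W'$. Conjugation by $\tilde g$ sends

$$x\mapsto\varepsilon(g)\,g(x),\qquad y\mapsto\varepsilon(g)^{-1}g(y),\qquad w\mapsto gwg^{-1}.$$

So $\tilde g$ covers the linear map $\varepsilon(g)^{-1}g$ of $\mathfrak h$. That map fixes $b$ and preserves the orbit $Wb$. Hence $\tilde g$ acts on the completion $\widehat M$ at $b$. Conjugation by $g$ permutes $S\setminus W'$ and preserves $c(s)$ and $\lambda_s$. Formula (6) therefore gives

$$\tilde g\,y^{(b)}\,\tilde g^{-1}=\big(\varepsilon(g)^{-1}gy\big)^{(b)} .$$

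Let $x_0\in\mathfrak h^*$ vanish on $\mathfrak h'$ and satisfy $x_0(b)=1$. Put $\xi=x_0-1$. On $\widehat M$, the operator $\xi$ commutes with every $\tilde g$ and with the Cherednik algebra of $W'$ on $\mathfrak h'$. So $\widehat M/\xi\widehat M$ is an $H(G')$-module. Define $RM$ to be its subspace of locally $\mathfrak h'$-nilpotent vectors.

Let $X$ be $\operatorname{Res}_bM$, viewed as a module on $\mathfrak h'$. By (BE2), $\widehat M$ is the completion of $\mathbb C[\xi]\otimes X$. Thus $\widehat M/\xi\widehat M$ is the completion of $X$, and $RM=X$. This proves (i) and exactness.

For $M=\Delta(\tau)$, we have $\widehat M/\xi\widehat M=\mathbb C[[\mathfrak h']]\otimes\tau$. So $RM$ is free over $\mathbb C[\mathfrak h']$. Its fibre at $0$ is $\tau$, on which $\tilde g$ acts by $\varepsilon(g)^{h_\tau-\psi}g$. Now (ii) follows from (4). ∎

Extend $R_{\ell,\psi}$ by zero on the other summands of $\mathcal O(G)$, and use the same symbol for the induced map on class functions. By (5) and (ii),

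$$\chi(gae^{u\Omega})=\sum_{\psi\in\Psi}e^{u\psi}\,(R_{\ell,\psi}\chi)(ga)\qquad\text{if }gb=e^ub\text{ and }a\in\mathbb CW'. \tag{13}$$

## 5. Supports and Harish-Chandra series

### 5.1. The general theorem

A *system* $\mathcal S$ assigns a subset $\mathcal S_Q\subset\operatorname{Irr}Q$ to each parabolic subgroup $Q\subset W$, subject to three conditions.

* **(S1)** The assignment is compatible with conjugation by $G$.
* **(S2)** If $\sigma\in\mathcal S_Q$ and $\sigma\succ\sigma'$, in the order defined by $\Omega_Q$, then $\sigma'\in\mathcal S_Q$.
* **(S3)** If $\mathcal S_Q\ne\emptyset$ and $Q'\subsetneq Q$, then $\mathcal S_{Q'}=\operatorname{Irr}Q'$.

Let $e_Q\in\mathbb CQ$ be the sum of the central idempotents of the members of $\mathcal S_Q$.

Let $\mathcal O_{\mathcal S}\subset\mathcal O(G)$ be the Serre subcategory of those $M$ such that, for every $Q$, the module $\operatorname{Res}_QM$ has no composition factor $L(\sigma)$ with $\sigma\in\mathcal S_Q$. Let $K_{\mathcal S}$ be the span of the classes of its objects.

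By (S2) and (2), the classes $[L(\sigma)]$ with $\sigma\notin\mathcal S_Q$ span the orthogonal complement of $\mathcal S_Q$. Hence

$$M\in\mathcal O_{\mathcal S}\iff [M]|_Q\perp\mathcal S_Q\ \text{ for all }Q. \tag{14}$$

Given a line $\ell$, restricting $\mathcal S$ to the parabolic subgroups of $W'$ gives a system $\mathcal S'$ for the datum of Section 4.

**Lemma 5.1.** *The map $R=R_{\ell,\psi}$ sends $K_{\mathcal S}$ into $K_{\mathcal S'}$, and $K_{\mathcal S}^\perp$ into $K_{\mathcal S'}^\perp$.*

*Proof.* For $M\in\mathcal O_\psi$ we have $[RM]|_{W'}=[M]|_{W'}$. The first assertion therefore follows from (14).

Let $X\in\mathcal O_{\mathcal S'}$, and put $Y=\mathbb CG\otimes_{\mathbb CW}\operatorname{Ind}_bX$. We claim that $Y\in\mathcal O_{\mathcal S}$. Its class is induced from $[X]|_{W'}$. Let $Q$ be a parabolic subgroup with $\mathcal S_Q\ne\emptyset$. By Mackey's formula for characters, $[Y]|_Q$ is a sum of terms

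$$\operatorname{Ind}_{Q'}^{Q}\big({}^g[X]|_{Q'}\big),\qquad Q'=Q\cap gW'g^{-1},\quad g\in G.$$

Each $Q'$ is parabolic, and ${}^g[X]|_{Q'}\perp\mathcal S_{Q'}$ by (S1). If $Q'=Q$, the term is thus orthogonal to $\mathcal S_Q$. If $Q'\ne Q$, the term is zero by (S3). The claim follows from (14).

By (3), the space $K_{\mathcal S}^\perp$ is spanned by the classes of the projectives $P=P(\tau)$ with $L(\tau)\notin\mathcal O_{\mathcal S}$. Take such a $P$. We may assume $P\in\mathcal O_\psi$, since otherwise $RP=0$. The module $RP$ is projective, because its restriction $\operatorname{Res}_bP$ is projective. By adjunction,

$$\operatorname{Hom}_{\mathcal O(G')}(RP,X)\subset\operatorname{Hom}_{\mathcal O(W')}(\operatorname{Res}_bP,X)=\operatorname{Hom}_{\mathcal O(G)}(P,Y).$$

The last space is zero, since $L(\tau)$ is not a composition factor of $Y$. By (3), $\langle[RP],[X]\rangle=0$. ∎

**Theorem 5.2.** *For every datum and every system $\mathcal S$,*

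$$K_{\mathcal S}=\{\chi:\ \chi(\Phi_F\,e_{W_F})=0\text{ for all eigenflags }F\}.$$

*Proof.* We use induction on $\dim\mathfrak h$. When $\mathfrak h=0$ there are no lines, and the argument below needs no inductive hypothesis. We first interpret the equations on the right.

*Eigenflags with $k=0$.* Their equations are $\chi(ge_W)=0$ for all $g\in G$. The idempotent $e_W$ is central in $\mathbb CG$. So these equations say that $\chi$ lies in the span of

$$J=\{\tau\in\operatorname{Irr}G:\ e_W\text{ acts by zero on }\tau\}.$$

By (S2), the set $J$ is upward closed for $\succ$. By (2), the equations are therefore equivalent to

$$\chi\in\operatorname{span}\{[L(\tau)]:\tau\in J\}. \tag{15}$$

*Eigenflags with $k\ge1$.* Let $F=(g;v_1,\dots,v_k;u_1,\dots,u_k)$ and $\ell=\mathbb Cv_1$. Let $v_j'$ be the projection of $v_j$ to $\mathfrak h'$. Then

$$F'=(g;\ v_2',\dots,v_k';\ u_2-u_1,\dots,u_k-u_1)$$

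is an eigenflag for the datum attached to $\ell$. We have $W'_{F'}=W_F$ and $\Phi_F=\Phi_{F'}e^{u_1\Omega}$. By (13),

$$\chi(\Phi_Fe_{W_F})=\sum_{\psi\in\Psi}e^{u_1\psi}\,(R_{\ell,\psi}\chi)(\Phi_{F'}e_{W_F}).$$

Every eigenflag $F'$ arises in this way, with $u_1$ an arbitrary logarithm of $\varepsilon(g)$. Varying $u_1$ separates the terms of the sum. By the inductive hypothesis, the equations with $k\ge1$ are therefore equivalent to

$$R_{\ell,\psi}\chi\in K_{\mathcal S'}\quad\text{for all }\ell\text{ and }\psi. \tag{16}$$

*Elements of $K_{\mathcal S}$ satisfy the equations.* Condition (16) holds by Lemma 5.1. If $L(\tau)\in\mathcal O_{\mathcal S}$, then its restriction to $\mathcal O(W)$ has $L(\tau_0)$ as a composition factor for every constituent $\tau_0$ of $\tau|_W$. So $\tau\in J$, which gives (15).

*The converse.* The Hermitian product is positive definite. It is therefore enough to show that a class function $\chi\in K_{\mathcal S}^\perp$ satisfying (15) and (16) is zero.

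By Lemma 5.1 and (16), every $R_{\ell,\psi}\chi$ lies in $K_{\mathcal S'}\cap K_{\mathcal S'}^\perp=0$. By (13) with $a=1$, the hypothesis of Theorem 3.1 holds. Together with (15), this shows that $\chi$ is a combination of classes $[L(\tau)]$ with $\tau\in J$ and $L(\tau)$ finite-dimensional.

Such a module has $\operatorname{Res}_QL(\tau)=0$ for $Q\ne W$. It also has $[L(\tau)]|_W\perp\mathcal S_W$, since $[L(\tau)]$ lies in the span of $J$. By (14), it belongs to $\mathcal O_{\mathcal S}$. Hence $\chi\in K_{\mathcal S}\cap K_{\mathcal S}^\perp=0$. ∎

### 5.2. Proof of Theorem B

Take $G=W$. Put $\mathcal S_Q=\operatorname{Irr}Q$ if $\mathfrak h^Q\not\subset Z$, and $\mathcal S_Q=\emptyset$ otherwise. This is a system. By (BE1), $\mathcal O_{\mathcal S}$ is the category of modules supported in $Z$. The idempotent $e_{W_F}$ is $1$ for $F\in\mathcal F_Z$ and $0$ otherwise. Now apply Theorem 5.2 and Lemma 2.1. ∎

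### 5.3. Harish-Chandra series

Suppose $L(\tau)$ has support $W\mathfrak h^Q$, and let $L(\sigma)$ be a simple quotient of $\operatorname{Res}_QL(\tau)$. By adjunction, $L(\tau)$ embeds in $\operatorname{Ind}_QL(\sigma)$. The module $L(\sigma)$ is finite-dimensional, so its restrictions to smaller parabolic subgroups vanish. Mackey's formula then shows that all composition factors of $\operatorname{Res}_QL(\tau)$ are $N_W(Q)$-conjugates of $L(\sigma)$. The conjugacy class of the pair $(Q,\sigma)$ labels the *Harish-Chandra series* of $L(\tau)$ [LS].

Theorem 5.2 determines this pair. Let $\Sigma\subset\operatorname{Irr}Q$ be $N_W(Q)$-stable and downward closed. Define a system as follows:

* $\mathcal S_{Q'}=\operatorname{Irr}Q'$ if $Q'$ contains no conjugate of $Q$;
* $\mathcal S_Q=\Sigma$, transported to the conjugates of $Q$;
* $\mathcal S_{Q'}=\emptyset$ otherwise.

Then $L(\tau)\in\mathcal O_{\mathcal S}$ if and only if $\sigma\notin\Sigma$, and Theorem 5.2 with Lemma 2.1 decides whether this holds. Letting $\Sigma$ grow by one orbit at a time identifies the orbit of $\sigma$.

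## 6. Hecke algebras: proof of Corollary C

Let $Z$ be the union of the reflecting hyperplanes, and put $\mathfrak h_{\rm reg}=\mathfrak h\setminus Z$. The functor $\mathrm{KZ}$ identifies the finite-dimensional $\mathcal H$-modules with the quotient of $\mathcal O$ by the modules supported in $Z$ [GGOR, Theorem 5.14]. The hypothesis $\dim\mathcal H=|W|$ needed there holds for all $W$ [E2]. The set $\mathcal F_Z$ consists of the eigenflags with $W_F=1$. So the first assertion follows from Theorem B.

For such an eigenflag, write $u_j=2\pi i\theta_j$ with $\theta_j\in\mathbb Q$. By the remark after Theorem B, the span of the $\Phi_F$ does not change if we require $0\le\theta_1<\dots<\theta_k$. Consider the arc

$$\gamma(z)=\sum_jz^{\theta_j}v_j,\qquad z=re^{2\pi i\varphi},\quad 0\le\varphi\le1 .$$

For a reflection $s\in W_{j-1}\setminus W_j$, the leading term of $\alpha_s(\gamma(z))$ is $\alpha_s(v_j)z^{\theta_j}$, which is nonzero. So for small $r$, the arc is a path in $\mathfrak h_{\rm reg}$ from a point $p$ to $wp$. It defines a conjugacy class $\beta_F$ in the braid group $\pi_1(\mathfrak h_{\rm reg}/W)$, independent of $r$. We call it the *algebraic braid* of $F$.

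The module $\mathrm{KZ}(\Delta(\tau))$ is the monodromy representation of the connection

$$d+\sum_{s\in S}\frac{2c(s)}{\lambda_s-1}\,(s-1)\,d\log\alpha_s$$

on the trivial bundle with fibre $\tau$. Put

$$X=\sum_ju_j(\Omega_{W_{j-1}}-\Omega_{W_j})=\sum_j(u_j-u_{j-1})\Omega_{W_{j-1}},$$

and let $x$ be the value of the trivial character on $X$. As $r\to0$, the pullback of the connection form to the path tends uniformly to $(X-x)\,d\varphi$.

Let $\beta_F$ act by $w$, followed by parallel transport from $wp$ back to $p$. This operator tends to $e^{X-x}w$, and its trace does not depend on $r$. By additivity,

$$\operatorname{tr}\big(\beta_F\mid\mathrm{KZ}(M)\big)=e^{-x}\,[M](\Phi_F)\qquad\text{for all }M\in\mathcal O .$$

For $k=1$ this is the familiar formula for roots of powers of the full twist; compare [BM]. The opposite convention for monodromy replaces $(w,u_j)$ by $(w^{-1},-u_j)$, and the resulting elements $\Phi_F$ span the same space.

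Suppose $\mathrm{KZ}(M)$ and $\mathrm{KZ}(M')$ have equal traces on all the $\beta_F$. By Theorem B, $[M]-[M']$ is a combination of classes of modules killed by $\mathrm{KZ}$. So $\mathrm{KZ}(M)$ and $\mathrm{KZ}(M')$ have the same composition factors. The converse is clear. ∎

## 7. Proof of Theorem D

Work over $\mathbb C[[\eta]]$ with the parameter $(1+\eta)c$. This replaces each $h_\sigma$ by $(1+\eta)h_\sigma$. Let $\iota:\Delta\to\nabla$ be the canonical map between the deformed standard and costandard modules of $\tau$. Grade both modules so that their lowest degree is $0$. In each degree they are free of the same finite rank.

The map $\iota$ is injective. Otherwise the lowest nonzero component of its kernel, in some degree $m>0$, would be killed by $\mathfrak h$. This would give $(1+\eta)(h_\sigma-h_\tau)=m$ for some $\sigma$, which is impossible.

By definition, $\Delta(\tau)^i$ is the image of $\iota^{-1}(\eta^i\nabla)$ in $\Delta(\tau)$. We have $\Delta(\tau)/\Delta(\tau)^1=L(\tau)$, and $\Delta(\tau)^i=0$ for large $i$. By the theory of elementary divisors, $Y=\operatorname{coker}\iota$ is isomorphic to $\bigoplus_{i\ge1}\Delta(\tau)^i$ as a graded $\mathbb CW$-module.

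**The sum formula.** Fix $\sigma$ and $m>0$. For a graded module $M$, put

$$C^p(M)=\operatorname{Hom}_W\big(\sigma,\ M_{m-p}\otimes\Lambda^p\mathfrak h^*\big).$$

There are two differentials. With $\mathrm i_y$ denoting contraction by $y$, they are

$$d=\sum_j x_j\otimes\mathrm i_{y_j},\qquad \partial=\sum_j y_j\otimes(x_j\wedge).$$

The complex $(C(\Delta),d)$ is a Koszul complex, and $(C(\nabla),\partial)$ is a polynomial de Rham complex. Both are exact.

By (4), the coefficient of $\sigma$ in $\sum_{i\ge1}[\Delta(\tau)^i]$ is $\sum_{m>0}E_m$, where

$$E_m=\sum_p(-1)^p\dim_{\mathbb C}C^p(Y)=\sum_p(-1)^p\dim_{\mathbb C}H_p(C(\nabla),d).$$

On $\Lambda\mathfrak h^*$ we have $s-1=\frac{\lambda_s-1}{2}(\alpha_s\wedge)\,\mathrm i_{\alpha_s^\vee}$. Together with (1), this gives the formula of [DO],

$$d\partial+\partial d=\mathrm{eu}+p-\Omega,$$

where $\Omega$ acts diagonally on the tensor product. On $C=C(\nabla)$, the right side is the nonzero scalar

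$$a=m+(1+\eta)(h_\tau-h_\sigma).$$

Let $B^p=\ker\partial\subset C^p$. For $v\in B^{p+1}$ we have $\partial dv=av$. Hence the modules $B^p\oplus dB^{p+1}$ form a $d$-acyclic subcomplex of $C$. Since $\partial$ is exact, it identifies the quotient in degree $p$ with $B^{p+1}/aB^{p+1}$. Using $B^0=0$ and $\operatorname{rk}C^p=\operatorname{rk}B^p+\operatorname{rk}B^{p+1}$, we obtain

$$E_m=\operatorname{ord}_\eta(a)\sum_p(-1)^p\operatorname{rk}B^{p+1}=\operatorname{ord}_\eta(a)\sum_p(-1)^{p-1}p\operatorname{rk}C^p .$$

Here $\operatorname{ord}_\eta(a)$ is $1$ if $m=h_\sigma-h_\tau$, and $0$ otherwise. By Newton's identity, the virtual representation

$$\sum_p(-1)^{p-1}p\;S^{m-p}\mathfrak h^*\otimes\Lambda^p\mathfrak h^*$$

has character $w\mapsto\operatorname{tr}_{\mathfrak h^*}(w^m)=\operatorname{tr}_{\mathfrak h}(w^{-m})$. So $E_m=\Gamma_{\sigma\tau}$ when $m=h_\sigma-h_\tau$, and $E_m=0$ otherwise. This proves the sum formula.

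**Blocks.** Suppose $\sigma\ne\tau$ and $\Gamma_{\sigma\tau}\ne0$. By orthogonality of characters, $h_\sigma\ne h_\tau$, so we may assume $\sigma\succ\tau$. The left side of the sum formula is a class in the block of $\tau$. Hence $\sigma$ lies in that block.

Conversely, by BGG reciprocity, the blocks are generated by the relation "$L(\tau')$ is a composition factor of $\Delta(\tau)$". If $\tau'\ne\tau$, such a factor occurs in $\Delta(\tau)^1$. By the sum formula, it then occurs in some $\Delta(\sigma)$ with $\sigma\succ\tau$ and $\Gamma_{\sigma\tau}\ne0$. Downward induction on $\tau$ shows that $\tau'$ and $\tau$ are connected in the graph.

Finally, $\mathrm{KZ}$ induces a bijection between the blocks of $\mathcal O$ and those of $\mathcal H$ [GGOR, Corollary 5.18]. ∎

## 8. Two examples

**Symmetric groups.** Let $S_n$ act on $\mathfrak h=\mathbb C^{n-1}$, with $n\ge2$. Condition (c) with $u=0$ forces $\chi$ to be supported on the $n$-cycles. So $\chi$ is a multiple of $\chi_0=\sum_i(-1)^i\Lambda^i\mathfrak h$. Since $h_{\Lambda^i\mathfrak h}=h_{\rm triv}+inc$, we have

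$$\chi_0(we^{u\Omega})=e^{uh_{\rm triv}}\det(1-e^{ncu}w).$$

Condition (c) for $w=1$ says that $r=nc$ is an integer. For an $n$-cycle, it then says that $\gcd(r,n)=1$. For every other $w$ it is automatic, since the set of eigenvalues of $w$ is closed under taking integer powers. Thus a nonzero finite-dimensional module exists exactly when $c=r/n$ with $\gcd(r,n)=1$, and there is then exactly one finite-dimensional simple module. This recovers the classification in [BEG].

**The group $G_4$.** Take $c(s)=(1-\lambda_s)/4$, so that $\Omega=-\frac12\sum_ss$. Let $\delta=\det_{\mathfrak h}$, and let $U$ be the irreducible representation of dimension $3$. The representations $1,\mathfrak h^*,\mathfrak h,U,\delta,\delta^2$ have $h_\tau=-4,-1,-1,0,2,2$. In this order, they give the following block of $\Gamma$:

$$\begin{pmatrix}2&1&1&0&-1&-1\\1&2&0&1&-1&1\\1&0&2&1&1&-1\\0&1&1&2&1&1\\-1&-1&1&1&2&0\\-1&1&-1&1&0&2\end{pmatrix}.$$

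The seventh irreducible representation gives a separate block $(2)$. The kernel of $\Gamma$ has basis

$$1-U+\delta+\delta^2,\qquad \mathfrak h^*-U+\delta,\qquad \mathfrak h-U+\delta^2 .$$

So there are exactly three finite-dimensional simple modules at this parameter: $L(1)$, $L(\mathfrak h^*)$ and $L(\mathfrak h)$.

## References

[BE] R. Bezrukavnikov, P. Etingof, *Parabolic induction and restriction functors for rational Cherednik algebras*, Selecta Math. 14 (2009); arXiv:0803.3639.

[BEG] Yu. Berest, P. Etingof, V. Ginzburg, *Finite dimensional representations of rational Cherednik algebras*, Int. Math. Res. Not. 2003, no. 19.

[BM] M. Broué, J. Michel, *Sur certains éléments réguliers des groupes de Weyl et les variétés de Deligne–Lusztig associées*, in Finite Reductive Groups, Progr. Math. 141, 1997.

[BPo] M. Balagović, C. Policastro, *Category O for the rational Cherednik algebra associated to the complex reflection group $G_{12}$*, arXiv:1011.4126.

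[BPu] M. Balagović, A. Puranik, *Irreducible representations of the rational Cherednik algebra associated to the Coxeter group $H_3$*, arXiv:1004.2108.

[C] T. Chmutova, *Representations of the rational Cherednik algebras of dihedral type*, arXiv:math/0405383.

[DO] C. Dunkl, E. Opdam, *Dunkl operators for complex reflection groups*, Proc. London Math. Soc. 86 (2003).

[E1] P. Etingof, *Supports of irreducible spherical representations of rational Cherednik algebras of finite Coxeter groups*, Adv. Math. 229 (2012).

[E2] P. Etingof, *Proof of the Broué–Malle–Rouquier conjecture in characteristic zero (after I. Losev and I. Marin–G. Pfeiffer)*, Arnold Math. J. 3 (2017).

[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[ES] P. Etingof, D. Stryker, *Short star-products for filtered quantizations, I*, arXiv:1909.13588.

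[GGJL] S. Griffeth, A. Gusenbauer, D. Juteau, M. Lanini, *Parabolic degeneration of rational Cherednik algebras*, arXiv:1502.08025.

[GGOR] V. Ginzburg, N. Guay, E. Opdam, R. Rouquier, *On the category O for rational Cherednik algebras*, Invent. Math. 154 (2003).

[GJ] S. Griffeth, D. Juteau, *W-exponentials, Schur elements, and the support of the spherical representation of the rational Cherednik algebra*, arXiv:1707.08196.

[GP] M. Geck, G. Pfeiffer, *On the irreducible characters of Hecke algebras*, Adv. Math. 102 (1993).

[KMP] J. Kamnitzer, M. McBreen, N. Proudfoot, *The quantum Hikita conjecture*, Adv. Math. 390 (2021).

[KT] S. Konstein, I. Tyutin, *The number of independent traces and supertraces on symplectic reflection algebras*, arXiv:1308.3190.

[L] I. Losev, *Supports of simple modules in cyclotomic Cherednik categories O*, arXiv:1509.00526.

[LM] S. Lyle, A. Mathas, *Blocks of cyclotomic Hecke algebras*, Adv. Math. 216 (2007).

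[LS] I. Losev, S. Shelley-Abrahamson, *On refined filtration by supports for rational Cherednik categories O*, arXiv:1612.08211.

[N1] E. Norton, *Irreducible representations of rational Cherednik algebras for exceptional Coxeter groups, part II*, arXiv:1612.08080.

[N2] E. Norton, *The finite-dimensional representations of the rational Cherednik algebra of $E_8$ when $c=1/3$*, arXiv:1612.09430.

[SV] P. Shan, E. Vasserot, *Heisenberg algebras and rational double affine Hecke algebras*, J. Amer. Math. Soc. 25 (2012).

[VV] M. Varagnolo, E. Vasserot, *Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case*, Duke Math. J. 147 (2009).

[W] S. Wilcox, *Supports of representations of the rational Cherednik algebra of type A*, arXiv preprint, December 2010.
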